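# Dimension drop for harmonic measure on dynamically defined Cantor sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The harmonic measure of a dynamically defined Cantor set has been expected to have smaller dimension than the set. We show that this is false for dynamics of class $C^r$, for every $r<2$, and true on the line for dynamics of class $C^\infty$. Counterexamples on the line exist exactly in the dimensions $0<s<1/2$, and planar ones exist in all dimensions $0<s<1$. Both results can be phrased in terms of whether a pressure function is affine. We also disprove three conjectures of Volberg on boundary ratios of harmonic functions.

**Keywords.** Harmonic measure, dynamically defined Cantor set, dimension drop, pressure function.

## 1. Introduction

Let $K\subset\mathbb C$ be a Cantor set of positive capacity. Its *harmonic measure* $\omega$, with pole at infinity, is its logarithmic equilibrium measure. Let $\underline d_\omega(x)$ and $\overline d_\omega(x)$ be the lower and upper limits of $\log\omega(B(x,r))/\log r$ as $r\to0$. We compare four characteristics:
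$$\gamma(K)=\inf_{K}\underline d_\omega,\quad d(K)=\inf\{\dim_HA:\omega(A)=1\},\quad D(K)=\dim_HK,\quad \Gamma(K)=\sup_{K}\overline d_\omega .$$

Let $1<r\le\infty$. A set $K\subset\mathbb R$ is a *$C^r$ dynamically defined Cantor set* [PT] if $K=\bigcap_nf^{-n}(I_1\cup\dots\cup I_N)$, where

- $I_1,\dots,I_N$ are disjoint compact intervals and $N\ge2$;
- $f$ is $C^r$ on each $I_i$, with $|f'|>1$;
- each $f(I_i)$ is the convex hull of some of the $I_j$, and the transition matrix is primitive.

In the plane we use the same name for the attractor of finitely many contracting $C^r$ embeddings of a closed disc into itself. We require the images to be disjoint and the differentials to be similarities at the points of the attractor.

The *dimension drop problem* asks whether $d(K)<D(K)$ for every dynamically defined Cantor set.

### 1.1. Background and previous results

Dimension drop was discovered by Carleson [Ca]. It has been proved for self-similar Cantor sets [MV, Ba, UZ], for real-analytic repellers on the line [Vo1, UZ], for disconnected polynomial Julia sets [Zd], and for some non-autonomous linear constructions [BZ]. In all these works the dynamics is holomorphic.

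Spectral theory supplies examples with less regular dynamics. Damanik, Gorodetski and Yessen [DGY] proved that the spectrum of the Fibonacci Hamiltonian is dynamically defined, and that it satisfies $d<D$, as Simon had conjectured. Here $\omega$ is the density of states measure. Cao and Yu treated other frequencies.

**Theorem A** ([CY, Theorem 1.1]). *Let $K$ be the spectrum of a Sturm Hamiltonian whose frequency has an eventually periodic continued fraction and whose coupling is at least $240$. Then $\gamma(K)<d(K)<D(K)<\Gamma(K)$.*

They present this as a case of the general conjecture that $d<D$ for dynamically defined planar sets [CY, Remark 1.2(5)].

Other results use no dynamics. Call $K$ *$s$-regular* if $\mathcal H^s(K\cap B(x,r))$ is comparable to $r^s$ for $x\in K$ and $r<\operatorname{diam}K$.

**Theorem B.** *(i) (Jones and Wolff, see [GM].) Every planar $K$ has $d(K)\le1$.*

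*(ii) (Tolsa [To].) If $K\subset\mathbb R$ is $s$-regular and $1/2\le s<1$, then $d(K)<s$.*

See [Az, CT] for non-flat regular sets. In the opposite direction, David, Jeznach and Julia [DJJ] built $s$-regular sets with $\omega$ comparable to $\mathcal H^s$ for small $s$. Cai, Jeznach and Tolsa have recently given further circular and flat examples [CJT1, CJT2]. As far as we know, none of these sets has been shown to be dynamically defined.

### 1.2. Main results

**Theorem 1.1.** *Assume one of the following:*

*(R) $0<s<1/2$ and $0<\alpha<1-2s$;*

*(C) $0<s<1$ and $0<\alpha<1-s$.*

*Then there is a $C^{1+\alpha}$ dynamically defined Cantor set $K$, lying in $\mathbb R$ in case (R) and in $\mathbb C$ in case (C), such that:*

*(i) $\omega=\mathcal H^s|_K/\mathcal H^s(K)$, and this is the measure of maximal entropy;*

*(ii) $\gamma(K)=d(K)=D(K)=\Gamma(K)=s$.*

**Theorem 1.2.** *Every $C^\infty$ dynamically defined Cantor set $K\subset\mathbb R$ satisfies $d(K)<D(K)<\Gamma(K)$.*

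One step of the proof of Theorem 1.2 adapts an argument of Volberg about boundary ratios of harmonic functions. He conjectured that its conclusion remains true off the line. The next theorem shows that it does not.

**Theorem 1.3.** *There are a Lipschitz graph $K$ over a self-similar Cantor subset of $\mathbb R$, a neighbourhood $U$ of $K$, and a positive harmonic function $v$ on $U\setminus K$ vanishing on $K$, with the following property. If $G$ is the Green function of $\mathbb C\setminus K$, then $v(z)/G(z)\to|e^{\zeta}|$ as $z\to\zeta\in K$.*

**Remark 1.4.**

1. By Theorems 1.1 and B(ii), a dynamically defined $K\subset\mathbb R$ with $d(K)=D(K)=s$ exists if and only if $0<s<1/2$. By Theorem B(i), the range in (C) cannot be extended beyond $1$.
2. Taking $s$ small gives counterexamples of class $C^r$ for each $r<2$. We do not decide the classes $2\le r<\infty$, and Theorem 1.2 concerns only the line.
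3. The inequality $d<D$ of [DGY, CY] cannot be deduced from the spectrum being dynamically defined.
4. What Theorem 1.1 adds to [DJJ, CJT1, CJT2] is the dynamics. Theorem 1.2 removes the analyticity assumption from Volberg's theorem [Vo1].
5. Conjectures 1.3–1.5 of [Vo2] predict that two harmonic functions as in Theorem 1.3 are proportional. Since $|e^\zeta|$ is injective on $K$, all three are false.

### 1.3. Ideas of the proof

Our results can be phrased in the language of [CY]. There $\omega$ is comparable to the measure of maximal entropy, and the four characteristics are read off the pressure of the potential $\log|K_w|$, where $K_w$ runs over the cylinders. This pressure is strictly convex as soon as cylinders of the same generation have unbounded length ratios.

In Theorem 1.1 these ratios stay bounded. As in [DJJ], we equalize the logarithmic potential one generation at a time by adjusting the sizes of the clusters. We place the children of a cluster at polynomial preimages, in the spirit of Brolin [Br], and add a Möbius correction which makes the error quadratic. The construction then forgets its past exponentially fast. As in Sullivan's theory of scaling functions [Su], this makes the shift $C^{1+\alpha}$.

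For Theorem 1.2 we suppose that the pressure is affine. A blow-up gives an unbounded Cantor set on which $\mathcal H^s$ has constant potential. A unique continuation argument turns its smooth local symmetries into global affine ones, and there are too many of these.

Sect. 2 introduces the pressure function. Sect. 3 contains the construction and Sect. 4 the blow-up. Theorems 1.1 and 1.2 are proved in Sect. 5, using a rigidity lemma proved in Sect. 6. Appendix A proves Theorem 1.3.

**Notations.** We write $a\sim b$ if $C^{-1}b\le a\le Cb$. The diameter of a set $A$ is $|A|$. For words, $|w|$ is the length, $w|n$ the prefix of length $n$, and $w\wedge v$ the longest common prefix. Proofs of claims are enclosed in $\lhd$ and $\rhd$.

## 2. Relevant facts about potentials and the pressure function

Put $U^\nu(z)=\int\log|z-y|\,d\nu(y)$. We use two standard facts [Ra].

**(P1)** $U^\omega$ is constant on $K$ outside a polar set. Conversely, a probability measure on $K$ whose potential is a finite constant on $K$ equals $\omega$.

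**(P2)** Consider measures on a fixed compact set with $|\nu|(B(z,r))\le Cr^s$, for fixed $C,s>0$. They do not charge polar sets, and their potentials are continuous. For such measures, weak convergence implies locally uniform convergence of the potentials.

Let $K\subset\mathbb R$ be dynamically defined, and put $s=D(K)$ and $\mu=\mathcal H^s|_K$. For an admissible word $w=w_1\cdots w_n$, let $\phi_w:I_{w_n}\to I_w$ be the corresponding branch of $f^{-(n-1)}$, and let $K_w=K\cap I_w$. By bounded distortion [PT, Fa], we have $0<s<1$, the set $K$ is $s$-regular, and
$$\mu(K_w)\sim|K_w|^s,\qquad |K_{wi}|\sim|K_w|,\qquad \operatorname{dist}(K_w,K\setminus K_w)\ge c|K_w|.\tag{2.1}$$
Also $|I_w|\sim|K_w|$, these lengths decay exponentially, and $\operatorname{dist}(I_w,K\setminus K_w)\ge c|I_w|$.

Define
$$\mathbf P(t)=\limsup_{n\to\infty}\frac1n\log\sum_{|w|=n}\omega(K_w)^t|K_w|^{(1-t)s},\qquad0\le t\le1 .$$
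This function is convex and $\mathbf P(0)=\mathbf P(1)=0$. When $\omega$ has maximal entropy, it is the pressure function of [CY] up to affine changes. Part (1) below is the converse of the criterion in [CY, Proposition 2.3(3)].

**Proposition 2.1.** *Assume (2.1).*

*(1) Suppose that $K$ is coded by the full shift on $N$ letters, that $\omega(K_w)=N^{-|w|}$, and that $|K_w|\sim|K_v|$ whenever $|w|=|v|$. Then $\mathbf P\equiv0$ and all four characteristics equal $s$.*

*(2) If $\mathbf P(1/2)<0$, then $d(K)<s<\Gamma(K)$.*

*Proof.* By (2.1), local dimensions can be computed along cylinders.

(1) Since $\sum_{|w|=n}|K_w|^s\sim1$, we have $|K_w|^s\sim N^{-n}=\omega(K_w)$. Both assertions follow.

(2) For some $\epsilon>0$ we have $\sum_{|w|=n}\sqrt{\omega(K_w)\mu(K_w)}\le Ce^{-2\epsilon n}$. So the cylinders with $\omega(K_w)\le e^{2\epsilon n}\mu(K_w)$ have total $\omega$-measure at most $Ce^{-\epsilon n}$. Since $|K_w|\ge ce^{-Cn}$, the Borel–Cantelli lemma gives $\overline d_\omega\le s-\epsilon'$ at $\omega$-almost every point, with $\epsilon'>0$. Exchanging $\omega$ and $\mu$ gives $\underline d_\omega\ge s+\epsilon'$ at $\mu$-almost every point. ∎

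## 3. Structure of the Cantor sets with affine pressure

Fix $s,\alpha$ as in Theorem 1.1. Let $N$ be a sufficiently large even integer and put $\lambda=N^{-1/s}$. In this section constants do not depend on $N$ unless they carry the subscript $N$.

### 3.1. The nodes

For $1\le j\le N$ define:

- in case (R), $\xi_j=-\cos\frac{(2j-1)\pi}{2N}$, $\ \sigma_j=\sin\frac{(2j-1)\pi}{2N}$, $\ \sigma_*=1/N$ and $\mathbb G=\{\pm1\}$;
- in case (C), $\xi_j=e^{2\pi ij/N}$, $\ \sigma_j=\sigma_*=1$ and $\mathbb G=\{\kappa:\kappa^N=1\}$.

The group $\mathbb G$ permutes the nodes $\xi_j$. Moreover $\sum_j\xi_j=0$ and $\sigma_*\le\sigma_j\le1$.

The polynomial $T(z)=\prod_j(z-\xi_j)$ is the monic Chebyshev polynomial in case (R), and $z^N-1$ in case (C). Hence there are $\tau>0$ and $\kappa_j\in\mathbb G$ such that
$$T'(\xi_j)=\frac{\tau\kappa_j}{\sigma_j},\qquad\frac{\sigma_i+\sigma_j}{|\xi_i-\xi_j|}\le\frac N{\|i-j\|}\quad(i\ne j),\tag{3.1}$$
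where $\|i-j\|=\operatorname{dist}(i-j,N\mathbb Z)$. Indeed, the last quotient equals $|\cot\frac{(i-j)\pi}{2N}|$ in case (R) and $|\csc\frac{(i-j)\pi}N|$ in case (C).

Put
$$\eta=\lambda N/\sigma_*,\qquad\beta=\lambda^\alpha,\qquad L=4\log N,\qquad\varepsilon=L^2\eta .$$
Then $\eta=\lambda^{1-2s}$ in case (R) and $\eta=\lambda^{1-s}$ in case (C). So $\beta\to0$ and $L\varepsilon/\beta\to0$ as $N\to\infty$.

### 3.2. One step of the construction

Let $W$ be a finite set, with fixed numbers $\kappa_w\in\mathbb G$ for $w\in W$. Let $a\in\mathbb C^W$, and let $q=(q_{wv})$ be a complex $W\times W$ matrix with zero diagonal. We use the norms
$$\|a\|=\max_w|a_w|,\qquad\|q\|=\max_w\sum_v(|q_{wv}|+|q_{vw}|).$$

Suppose $\|a\|<L$ and $\|q\|<c_0$, where $c_0$ is a small absolute constant. The polynomial $z\prod_v(1+q_{wv}z)$ is $z+O(\|q\|)$ on $|z|\le5$. So it has an inverse $\zeta_w(z)=z+O(\|q\|)$ on $|z|<3$, holomorphic in $(q,z)$. Define
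$$t_w=\frac2{N-2}\sum_vq_{wv},\qquad\xi_{wj}=\frac{\xi_j}{1+t_w\xi_j},\qquad Y_w(z)=\zeta_w\Big(\frac z{1+t_wz}\Big).$$
For fixed $w,j$, write $\Lambda_v(z)=\log\big(1+q_{wv}Y_w(\xi_j)+q_{vw}\zeta_v(z)\big)$ and set
$$\begin{aligned}e_{wj}={}&-\log\zeta_w'(\xi_{wj})-(N-2)\log(1+t_w\xi_j)-\sum_k\log(1+t_w\xi_k)\\&+\sum_{v\ne w}\sum_k\Big[\Lambda_v(\xi_{vk})-\Lambda_v\Big(\frac{\kappa_w}{\kappa_v}e^{(a_w-a_v)/N}\xi_{wk}\Big)\Big].\end{aligned}\tag{3.2}$$
All logarithms are principal. The meaning of $e_{wj}$ will appear in Proposition 3.3.

**Lemma 3.1.** *Let $\|q\|,\|\tilde q\|\le\varepsilon$ and $\|a\|,\|\tilde a\|\le L/2$, and mark by a tilde the objects built from $(\tilde q,\tilde a)$. Then, with constants independent of $W$,*
$$\|Y_w-\mathrm{id}\|_{C^1(\overline{\mathbb D})}\le C\varepsilon,\qquad\|\tilde Y_w-Y_w\|_{C^1(\overline{\mathbb D})}\le C\|\tilde q-q\|,$$
$$|e_{wj}|\le CL\varepsilon^2,\qquad|\tilde e_{wj}-e_{wj}|\le CL\varepsilon\|\tilde q-q\|+C\varepsilon^2\|\tilde a-a\|.$$

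*Proof.* The function $Y_w(z)$ is holomorphic and bounded for $\|q\|<c_0$ and $|z|<2$, and equals $z$ at $q=0$. Cauchy's estimates give the first line.

The function $e_{wj}$ is holomorphic on $\{\|q\|<c_0,\ \|a\|<L\}$. Since $t_w=O(1/N)$, the first line of (3.2) is bounded there. In the second line, the two $N$-tuples of arguments of $\Lambda_v$ differ by $O(L/N)$ after a permutation. Also $|\Lambda_v'|\le C|q_{vw}|$ on $|z|\le2$. Hence $|e_{wj}|\le CL$.

Clearly $e_{wj}=0$ at $q=0$. We check that its linear part in $q$ vanishes too. Put $b=\sum_vq_{wv}$. To first order $\zeta_w(z)=z-bz^2$, so the first two terms of (3.2) contribute $2b\xi_j-(N-2)t_w\xi_j=0$. The linear parts of the other two terms are multiples of $\sum_k\xi_k=0$.

The Schwarz lemma on complex lines now gives $|e_{wj}|\le CL\|q\|^2$. Cauchy's estimates on $\{\|q\|<2\varepsilon,\ \|a\|<L\}$ give the last inequality. ∎

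### 3.3. The Cantor set and its harmonic measure

We attach a centre $x_w$ and a size $\ell_w=\lambda^{|w|}e^{a_w}$ to each word $w$ over $\{1,\dots,N\}$. Start with $x_\emptyset=a_\emptyset=0$ and $\kappa_\emptyset=1$. For $n\ge1$ put $\kappa_w=\kappa_{w_n}$. Given generation $n$, apply Sect. 3.2 with
$$W=\{1,\dots,N\}^n,\qquad q_{wv}=\frac{\ell_w}{x_w-x_v}\quad(w\ne v),$$
and define
$$x_{wj}=x_w+\ell_wY_w(\xi_j),\qquad a_{wj}=\frac N{N-1}(\log\sigma_j-e_{wj}).\tag{3.3}$$
In case (R) all these numbers are real.

**Lemma 3.2.** *The recursion is well defined, and the following hold in every generation $n\ge1$.*

*(1) $|a_w-\log\sigma_{w_n}|\le1$. In particular $\|a\|\le L/2$.*

*(2) If $w$ begins with $ui$ and $v$ begins with $uj$, where $i\ne j$, then $x_w-x_v=\ell_u(\xi_i-\xi_j)(1+O(\varepsilon))$.*

*(3) For each $w$ and $1\le k\le n$, we have $\sum_{v:\,|w\wedge v|=n-k}(|q_{wv}|+|q_{vw}|)\le CL\eta^k$. In particular $\|q\|\le\varepsilon$.*

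*Proof.* In generation $0$ we have $q=0$. Assume the assertions below generation $n$. Then (1) follows from (3.3) and Lemma 3.1.

With $m=|u|$ we have
$$x_w-x_v=\ell_u\big(Y_u(\xi_i)-Y_u(\xi_j)\big)+\sum_{l=m+1}^{n-1}\big(\ell_{w|l}Y_{w|l}(\xi_{w_{l+1}})-\ell_{v|l}Y_{v|l}(\xi_{v_{l+1}})\big).\tag{3.4}$$
By (1), $|\ell_u|\ge c\lambda^m\sigma_*$. Again by (1), for $1\le k\le n-m$,
$$|\ell_{w|m+k}|+|\ell_{v|m+k}|\le C\lambda^{m+k}\sigma_*^{1-k}(\sigma_i+\sigma_j).$$
So (3.1) gives
$$\frac{|\ell_{w|m+k}|+|\ell_{v|m+k}|}{|\ell_u||\xi_i-\xi_j|}\le\frac{C\eta^k}{N^{k-1}\|i-j\|}.\tag{3.5}$$
Now (2) follows from (3.4), (3.5) and Lemma 3.1.

For (3), use (2) and (3.5) with $k=n-m$. There are $N^{k-1}$ words $v$ for each $j$, and $\sum_{j\ne i}\|i-j\|^{-1}\le L$. ∎

For an infinite word put $x_w=\lim_nx_{w|n}$, and let $K$ be the set of these points. Part (2) passes to the limit, so
$$c_N\lambda^{|w\wedge v|}\le|x_w-x_v|\le C\lambda^{|w\wedge v|}.\tag{3.6}$$
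Thus $K$ is an $s$-regular Cantor set whose cylinders $K_w$ satisfy (2.1). Let $\nu$ be the probability measure with $\nu(K_w)=N^{-|w|}$.

**Proposition 3.3.** *The harmonic measure of $K$ is $\nu$.*

*Proof.* Let $P_n(z)=\prod_{|w|=n}(z-x_w)$ and $c_w=\ell_wP_n'(x_w)$. Then $P_n(x_w+\ell_wz)=c_wz\prod_v(1+q_{wv}z)$, which means that
$$P_n\big(x_w+\ell_w\zeta_w(z)\big)=c_wz.\tag{3.7}$$

**Claim.** *There are numbers $Z_n>0$ with $c_w=Z_n\kappa_we^{a_w/N}$ for all $|w|=n$.*

$\lhd$ This holds for $n=0$. Assume it for $n$, fix $w$, and consider the monic polynomial
$$Q=\prod_k(P_n-c_w\xi_{wk}).$$
By (3.7), $Q$ vanishes at the $N^{n+1}$ points $x_v+\ell_v\zeta_v(c_w\xi_{wk}/c_v)$. These are distinct, because each $\zeta_v$ is injective and the discs $B(x_v,4|\ell_v|)$ are disjoint. So they are all the zeros of $Q$. Those with $v=w$ are the points $x_{wk}$.

By (3.7) and the definition of $\xi_{wk}$,
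$$Q'(x_{wj})=\frac{c_w^N}{\ell_w\zeta_w'(\xi_{wj})}\prod_{k\ne j}(\xi_{wj}-\xi_{wk})=\frac{c_w^N\,T'(\xi_j)}{\ell_w\zeta_w'(\xi_{wj})(1+t_w\xi_j)^{N-2}\prod_k(1+t_w\xi_k)}.$$
For $v\ne w$ we have $x_{wj}-x_v-\ell_v\zeta_v(z)=(x_w-x_v)e^{\Lambda_v(z)}$. Hence $P_{n+1}'(x_{wj})/Q'(x_{wj})$ is the exponential of the second line of (3.2).

The induction hypothesis gives $c_w^N/\ell_w=Z_n^N\lambda^{-n}$. Therefore
$$c_{wj}=\lambda\tau Z_n^N\kappa_j\exp(a_{wj}+e_{wj}-\log\sigma_j).$$
By (3.3) the exponent equals $a_{wj}/N$. $\rhd$

By the Claim, the oscillation of $\log|P_n'(x_w)|$ over $|w|=n$ is at most $L$.

Let $x\in K_w$. The cylinder $K_w$ contributes $O_N(nN^{-n})$ to $U^\nu(x)$. If $y\in K_v$ and $|w\wedge v|=n-k$, then
$$\log|x-y|=\log|x_w-x_v|+O_N(\lambda^k).$$
There are at most $N^k$ such $v$, and $N\lambda<1$. Thus
$$U^\nu(x)=N^{-n}\log|P_n'(x_w)|+O_N(nN^{-n}).$$
Letting $n\to\infty$ shows that $U^\nu$ is constant on $K$. Now apply (P1). ∎

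### 3.4. Regularity of the shift

Fix a letter $i_0$ and define $\phi_{i_0}:K\to K$ by $\phi_{i_0}(x_w)=x_{i_0w}$.

**Lemma 3.4.** *If $w\ne v$ are infinite words and $m=|w\wedge v|\ge1$, then*
$$\frac{x_{i_0w}-x_{i_0v}}{x_w-x_v}=\lambda\big(1+O(\beta^m)\big).\tag{3.8}$$
*If $m=0$, the quotient is $\lambda\sigma_{i_0}^{N/(N-1)}(1+O(\varepsilon))$.*

*Proof.* The case $m=0$ follows from Lemma 3.2(2), since $e_{\emptyset j}=0$.

For $n\ge1$ let $(q,a)$ and $(\tilde q,\tilde a)$ be the data of generations $n$ and $n+1$. Identify each $w$ with $i_0w$, and call the other words of length $n+1$ *outer*. This identification preserves $\kappa_w$.

Extend $a$ by $\tilde a$ on the outer words. Extend $q$ by $\tilde q$ when both indices are outer, and by $0$ when exactly one is. The extended matrix is block diagonal, so the extension does not change $Y_w$ or $e_{wj}$. Put
$$A_n=\|\tilde a-a\|,\qquad B_n=\|\tilde q-q\|.$$
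We prove by induction that $A_n\le\beta^n$ and $B_n\le\varepsilon\beta^{n-1}$. Note that $\varepsilon\beta^{n-1}\le\beta^n$.

By Lemma 3.1, $A_1\le CL\varepsilon^2\le\beta$. Assume the bounds for $A_1,\dots,A_n$ and $B_1,\dots,B_{n-1}$.

Let $|w|=|v|=n$ and $m=|w\wedge v|\ge1$. Compare (3.4) for the pair $i_0w,i_0v$, divided by $\lambda$, with (3.4) for the pair $w,v$. By Lemma 3.1, the first terms differ by at most $C\beta^m|\ell_u||\xi_i-\xi_j|$. The terms of index $l$ differ by at most $C\beta^l(|\ell_{w|l}|+|\ell_{v|l}|)$. By (3.5), the estimate (3.8) therefore holds for these finite words. Consequently $|\tilde q_{wv}-q_{wv}|\le C\beta^m|q_{wv}|$.

The remaining entries of $\tilde q-q$ have $m=0$ or exactly one outer index. By Lemma 3.2(3) they contribute at most $CL\eta^n$ to the norm. The same lemma gives
$$B_n\le CL\sum_{k=1}^n\eta^k\beta^{n-k}\le CL\eta\beta^{n-1}\le\varepsilon\beta^{n-1}.$$
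Then (3.3) and Lemma 3.1 give
$$A_{n+1}\le CL\varepsilon^2\beta^{n-1}+C\varepsilon^2\beta^n\le\beta^{n+1}.$$
This closes the induction, and (3.8) passes to infinite words. ∎

## 4. Smooth Cantor sets and their blow-ups

In this section $K\subset\mathbb R$ is $C^\infty$ dynamically defined and $s=D(K)$.

**Definition 4.1.** A nonempty closed set $E\subset\mathbb R$ is *balanced* if $\nu=\mathcal H^s|_E$ satisfies $\nu(B(x,r))\sim r^s$ for all $x\in E$ and all $r>0$, and
$$\int\log\frac{|x-y|}{|x'-y|}\,d\nu(y)=0\qquad(x,x'\in E).\tag{4.1}$$

The integral converges absolutely because $s<1$. The dichotomy at the start of the next proof goes back to Bourgain [Bo] and Batakis [Ba].

**Lemma 4.2.** *Suppose $\mathbf P(1/2)=0$. Then there are a letter $a$ and an increasing $C^2$ diffeomorphism $k:I_a\to[0,1]$ such that the potential of $\mathcal H^s|_{k(K_a)}$ is Lipschitz on $k(K_a)$.*

*Proof.* For $\omega(K_w)>0$ put
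$$\mathcal A_l(w)=\sum_{|v|=l}\Big(\frac{\omega(K_{wv})}{\omega(K_w)}\cdot\frac{\mu(K_{wv})}{\mu(K_w)}\Big)^{1/2}\le1 .$$
If $\sup_w\mathcal A_l(w)<1$ for some $l$, iteration gives $\mathbf P(1/2)<0$. So there are words $w^l$ with $\mathcal A_l(w^l)\to1$. We pass to subsequences freely, and assume that all $w^l$ end in the same letter $a$.

Choose affine maps $R_l$ such that $R_l\circ\phi_{w^l}$ maps $I_a$ increasingly onto $[0,1]$. These maps are bounded in $C^3$, and their derivatives are bounded below. This is seen by differentiating the Birkhoff sum for $\log|\phi_{w^l}'|$. So they converge in $C^2$ to a diffeomorphism $k$.

Let $\omega_l,\mu_l$ be the images under $R_l$ of the normalized restrictions of $\omega,\mu$ to $K_{w^l}$. Then $\mu_l$ converges to the normalized measure $\mathcal H^s|_{k(K_a)}$, which we call $\mu_\infty$. Since $\mathcal A_l(w^l)\to1$, the two probability vectors in its definition become close in $\ell^1$. The rescaled cylinders shrink, so $\omega_l\to\mu_\infty$ as well.

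By (P1), $U^{\omega_l}=h_l$ holds $\mu_l$-almost everywhere, where $h_l=\mathrm{const}-U^{\omega_l'}$. Here $\omega_l'$ is a positive measure supported at distance at least $c$ from $[0,1]$. Since $h_l''(x)=\int(x-y)^{-2}d\omega_l'(y)$, we have $\max h_l''\le C\min h_l''$ on $[0,1]$.

Since $\mu_l(B(x,r))\le Cr^s$, Fubini's theorem gives $\int|h_l|\,d\mu_l\le C$. Hence $|h_l|\le C$ at three uniformly separated points. The mean value theorem then bounds $h_l''$ at one point, and so on all of $[0,1]$. It follows that $h_l$ is bounded in $C^2[0,1]$ and converges uniformly to a Lipschitz function $h$.

For continuous $\vartheta$ we have $\int U^{\vartheta\mu_l}d\omega_l=\int\vartheta h_l\,d\mu_l$. By (P2) we may pass to the limit. So $U^{\mu_\infty}=h$ almost everywhere, and by continuity everywhere on $k(K_a)$. ∎

**Proposition 4.3.** *Suppose $\mathbf P(1/2)=0$. Then there is a balanced set $E\ni0$ with the following properties.*

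*(1) $\lambda E=E$ for some $\lambda\in(0,1)$.*

*(2) There are an open interval $J\ni0$, with $E_0=E\cap J$ compact, and an increasing $C^\infty$ diffeomorphism $g:J\to g(J)$ such that $g(E_0)=E\cap g(J)$ and $g(0)\ne0$.*

*Proof.* Take $a,k$ from Lemma 4.2. Choose two inverse branches $\phi,\phi_*:I_a\to I_a$ of iterates of $f$ with different fixed points. After squaring, both are increasing.

Extend them as smooth contractions to an open interval $I\supset I_a$. Take $I$ so small that $K\cap I=K_a$, $K\cap\phi(I)=\phi(K_a)$ and $K\cap\phi_*(I)=\phi_*(K_a)$. By Sternberg's theorem [Ste], there is an increasing $C^\infty$ diffeomorphism $\chi:I\to J$ with $\chi\circ\phi=\lambda\chi$, where $0<\lambda<1$.

Put $E_0=\chi(K_a)$. Then $\lambda E_0=E_0\cap\lambda J$. Hence $E=\bigcup_{j\ge0}\lambda^{-j}E_0$ is closed, $E\cap J=E_0$ and $\lambda E=E$. By scaling, $\nu=\mathcal H^s|_E$ satisfies the bounds of Definition 4.1 at all radii. The map $g=\chi\circ\phi_*\circ\chi^{-1}$ satisfies (2).

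It remains to prove (4.1). Put $\psi=k\circ\chi^{-1}$. The kernel $\log\frac{\psi(x)-\psi(y)}{x-y}$ is Lipschitz. So Lemma 4.2 shows that
$$x\mapsto\int_{E_0}\log|x-y|\,\psi'(y)^s\,d\nu(y)$$
is Lipschitz on $E_0$. Given $x,x'\in E$, evaluate this function at $\lambda^jx$ and $\lambda^jx'$ for large $j$, and rescale. We obtain
$$\Big|\int_{\lambda^{-j}E_0}\log\frac{|x-y|}{|x'-y|}\,\psi'(\lambda^jy)^s\,d\nu(y)\Big|\le C\lambda^{j(1-s)}|x-x'| .$$
Dominated convergence gives (4.1). ∎

## 5. Proofs of Theorems 1.1 and 1.2

### 5.1. Proof of Theorem 1.1

Let $K$ be the set of Sect. 3. By Lemma 3.4 and (3.6),
$$|\phi_i(x)-\phi_i(y)-\lambda(x-y)|\le C_N|x-y|^{1+\alpha}\qquad(x,y\in K).\tag{5.1}$$
We first extend the maps $\phi_i$.

*Case (R).* By Lemma 3.4, all difference quotients of $\phi_i$ lie in $[\lambda/(3N),2\lambda]$. Fix $b\in C_c^\infty(0,1)$ with $0\le b\le1+N^{-2}$ and $\int b=1$. On a gap $(x,y)$ of $K$ where the difference quotient is $m$, extend $\phi_i$ by requiring
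$$\phi_i'(t)=\lambda+(m-\lambda)\,b\Big(\frac{t-x}{y-x}\Big).$$
Extended by the value $\lambda$ on $K$, the right side takes values in $(0,1)$. It is $\alpha$-Hölder by (5.1). Since $\phi_i$ is Lipschitz and $K$ has length zero, it is the derivative of $\phi_i$ everywhere.

By Lemma 3.2(2), the images $I_i$ of the convex hull of $K$ are disjoint. So $K$ is dynamically defined by the map equal to $\phi_i^{-1}$ on $I_i$.

*Case (C).* By Lemma 3.4, the function $\phi_i(z)-\lambda z$ has Lipschitz constant $O(\lambda\beta)$ on $K$. Take its Whitney extension with zero first derivatives on $K$ [St, Ch. VI]. The extension still has Lipschitz constant $O(\lambda\beta)$, and it is $C^{1+\alpha}$ by (5.1).

Thus $\phi_i$ becomes a contracting embedding of $\overline B(0,2)$ into $B(\xi_i,10\lambda)$. These discs are disjoint because $\lambda N$ is small. So $K$ is dynamically defined.

In both cases $D\phi_i=\lambda\,\mathrm{Id}$ on $K$. Hence
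$$\mathcal H^s(K_w)=\lambda^{s|w|}\mathcal H^s(K)=N^{-|w|}\mathcal H^s(K).$$
Together with Proposition 3.3, this proves (i). Part (ii) follows from (3.6) and Proposition 2.1(1). ∎

### 5.2. Proof of Theorem 1.2

We need a rigidity statement, whose proof occupies Sect. 6.

**Lemma 5.1.** *Let $E\ni0$ be a balanced set with property (2) of Proposition 4.3. Then there is a real affine map $A$ with $A(E)=E$ and $A(0)\ne0$.*

Suppose $\mathbf P(1/2)=0$. Take $E,\lambda$ from Proposition 4.3 and $A$ from Lemma 5.1. Then $E$ is invariant under the translation
$$x\mapsto\lambda A(\lambda^{-1}A^{-1}x)=x+(\lambda-1)A(0).$$
Conjugating by powers of $\lambda$, we see that $E$ is invariant under arbitrarily small nonzero translations. As $E$ is closed, $E=\mathbb R$. This contradicts $s<1$.

Hence $\mathbf P(1/2)<0$, and Proposition 2.1(2) completes the proof. ∎

## 6. Proof of Lemma 5.1

Put $\Omega=\mathbb C\setminus E$, $\ \delta(z)=\operatorname{dist}(z,E)$, and
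$$u(z)=\int\log\frac{|z-y|}{|y|}\,d\nu(y),\qquad F(z)=\int\frac{d\nu(y)}{z-y}.$$
The function $u$ is continuous, harmonic on $\Omega$, and zero on $E$. The function $F$ is holomorphic on $\Omega$, and
$$|F^{(k)}|\le C_k\delta^{s-1-k},\qquad|F(x+iy)|\ge cy^{s-1}\quad(x\in E,\ y>0).\tag{6.1}$$

On a bounded gap $O$ of $E$ we have $u'=F$ and $u''\le-c|O|^{s-2}$. So $u>0$ on $O$, and
$$\int_Ou\ge c|O|^{1+s}.\tag{6.2}$$
On an unbounded gap, $u$ increases away from $E$. Also $u(x+iy)$ increases strictly with $|y|$. Thus $u>0$ on $\Omega$.

We write $O(\delta^\infty)$ for a quantity bounded by $C_m\delta^m$ for every $m$.

**Step 1: $g$ is affine to infinite order on $E_0$.**

This step adapts Volberg's argument [Vo2, Sect. 3]. Put $\rho=(g')^s$, so that $\nu|_{g(E_0)}=g_*(\rho\,\nu|_{E_0})$. The kernel
$$\frac{g'(x)\rho(y)}{g(x)-g(y)}-\frac{\rho(x)}{x-y}$$
is smooth on $J\times J$. Hence there is $H\in C^\infty(J)$ such that
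$$g'\cdot F\circ g-\rho F=H\quad\text{on }J\setminus E.\tag{6.3}$$

On a bounded gap $O$ of $E_0$, the function $u\circ g-\rho u$ has derivative $H-\rho'u$ and vanishes at both ends. Thus
$$\int_OH=\int_O\rho'u .$$
Small gaps accumulate at every point of $E_0$, and the right side is $o(|O|)$. So $H=0$ on $E_0$. The left side is then $O(|O|^2)$, and (6.2) forces $\rho'=0$ on $E_0$. Since $E_0$ is perfect, $H$ and $g''$ vanish to infinite order on $E_0$.

**Step 2: $F$ is invariant to infinite order.**

For $x\in E_0$ put $A_x\zeta=g(x)+g'(x)(\zeta-x)$ and
$$\mathcal D_x(\zeta)=g'(x)^{1-s}F(A_x\zeta)-F(\zeta).$$
Let $z\in\Omega$ be close to $E_0$, let $\delta=\delta(z)$, and let $|x-z|\le2\delta$. We show that, uniformly in $x$ and $z$,
$$\mathcal D_x^{(k)}(z)=O(\delta^\infty)\quad\text{for each }k.\tag{6.4}$$

Since $s<1$, the set $E$ is porous. So $[x-\delta,x+\delta]$ contains an interval of length $c\delta$ at distance at least $c\delta$ from $E$. On this interval $\mathcal D_x=O(\delta^\infty)$, by Step 1, (6.1) and (6.3).

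Join the midpoint of the interval to $z$ by a vertical segment, a horizontal segment at height $\pm\delta$, and another vertical segment. This path has length $O(\delta)$ and stays at distance $c\delta$ from $E$. Every point of $A_x^{-1}(E)\cap B(x,20\delta)$ is within $O(\delta^2)$ of $E$. So $\mathcal D_x$ is holomorphic and $O(\delta^{s-1})$ on the $c\delta/2$-neighbourhood of the path.

The two-constants theorem, applied along a chain of boundedly many discs, gives $\mathcal D_x=O(\delta^\infty)$ on $B(z,c\delta/4)$. Cauchy's estimates give (6.4). The argument also shows that $\delta(A_xz)\sim\delta$.

**Step 3: a nondegenerate family of jets.**

Define $\varrho$ on $\Omega$ by $\varrho(z)^{s-2}=\int|z-y|^{-2}d\nu(y)$. Then $\varrho\sim\delta$ and $|\nabla^k\varrho|\le C_k\delta^{1-k}$. Moreover
$$(2-s)\,\partial\bar\partial\log\frac1\varrho=\frac{\iint|y-y'|^2|z-y|^{-4}|z-y'|^{-4}\,d\nu(y)\,d\nu(y')}{2\big(\int|z-y|^{-2}d\nu(y)\big)^2}\ge\frac c{\varrho^2}.\tag{6.5}$$

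For an integer $M$, for $(w,t)\in\Omega\times\mathbb C$ and for $X\in\mathbb C^{M+1}$, put
$$S(w,t)=\big(e^{(k+1-s)t}F^{(k)}(w)\big)_{k=0}^M,\qquad\|X\|_z^2=\sum_{k=0}^M\varrho(z)^{2(k+1-s)}|X_k|^2 .$$

**Claim.** *There are $M$ and $c>0$ such that, for all $w\in\Omega$ and $a,b\in\mathbb C$,*
$$\|a\varrho(w)\partial_wS(w,0)+b\,\partial_tS(w,0)\|_w\ge c(|a|+|b|).$$

$\lhd$ The vector on the left is the $M$-jet at $\zeta=w$ of
$$\big(a\varrho(w)+b(\zeta-w)\big)F'(\zeta)+b(1-s)F(\zeta).$$
If the claim fails, then for each $M$ there are $w_M$ and $|a_M|+|b_M|=1$ making its norm at most $1/M$. Rescale by real affine maps so that $\varrho(w_M)=1$ and a point of $E$ nearest to $w_M$ is the origin.

Along a subsequence, the points, the coefficients and the rescaled measures converge. The limit measure still gives mass $\sim r^s$ to balls centred on its support. Its Cauchy transform $F_\infty$ satisfies (6.1) and
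$$\big(a+b(\zeta-w)\big)F_\infty'+b(1-s)F_\infty=0 .$$
So either $F_\infty$ is constant, or $|F_\infty|=C|\zeta-\zeta_0|^{s-1}$ for some $\zeta_0$. Both contradict (6.1), by which $F_\infty$ is unbounded near every point of an infinite set. $\rhd$

We increase $M$ by one, so that the Claim already holds for the components $k\le M-1$.

**Step 4: a differential inequality.**

Let $z,x$ be as in Step 2, and put $\tau_1=\varrho(z)\partial_wS(w,t)$ and $\tau_2=\partial_tS(w,t)$. Consider the two equations
$$\langle S(w,t)-S(z,0),\tau_i\rangle_z=0,\qquad i=1,2,\tag{6.6}$$
for $(w,t)$ near $(w_0,t_0)=(A_xz,\log g'(x))$. The vector $S(w_0,t_0)-S(z,0)$ is the $M$-jet of $\mathcal D_x$ at $z$. By (6.4) it is $O(\delta^\infty)$.

In the variables $z/\delta$, $w/\delta$, $t$, the left sides of (6.6) have uniformly bounded first and second derivatives. Their differential in $(w/\delta,t)$ at $(w_0,t_0)$ is the Gram matrix of $\tau_1,\tau_2$, up to bounded invertible factors and an error $O(\delta^\infty)$. By the Claim it is uniformly invertible.

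The implicit function theorem therefore gives a fixed $c_1>0$ with the following property. For small $\delta$, the system (6.6) has exactly one solution with $|w-w_0|<c_1\delta$ and $|t-t_0|<c_1$. This solution equals $(w_0,t_0)+O(\delta^\infty)$. By Step 1, another admissible $x$ changes $(w_0,t_0)$ by $O(\delta^\infty)$, and so gives the same solution.

We obtain smooth functions $w(z),t(z)$ on $U\setminus E$, where $U$ is a neighbourhood of $E_0$ with $U\cap E=E_0$. They satisfy $|\nabla w|\le C$ and $|\nabla t|\le C/\delta$. Put
$$V(z)=S(w(z),t(z))-S(z,0).$$

Since $S$ is holomorphic, $\bar\partial V$ lies in the span of $\tau_1,\tau_2$. Applying $\bar\partial$ to (6.6) gives $|\langle\bar\partial V,\tau_i\rangle_z|\le C\|V\|_z/\varrho$. By the Claim,
$$\|\bar\partial V\|_z\le\frac{C}{\varrho}\|V\|_z,\qquad\|V\|_z=O(\delta^\infty).\tag{6.7}$$

**Step 5: $V$ vanishes near $E_0$.**

We use Carleman's method. For $h\in C_c^\infty(\Omega)$ and smooth real $\varphi$, integration by parts gives
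$$\int|\bar\partial h|^2e^\varphi=\int|\partial h+h\,\partial\varphi|^2e^\varphi+\int|h|^2\,\partial\bar\partial\varphi\,e^\varphi .$$
Take $\theta\in C_c^\infty(U)$ equal to $1$ near $E_0$. Apply the identity to $h=\theta V_k$ and
$$\varphi=2(Q-k-1+s)\log(1/\varrho)-Ru,\qquad Q>M+1,\ R>0 .$$
An additional cutoff near $E_0$ is needed, and it can be removed by (6.7). Since $u$ is harmonic, summing over $k$ and using (6.5) and (6.7) gives
$$\big(c(Q-M-1)-C\big)\int\theta^2\|V\|_z^2\,\varrho^{-2Q-2}e^{-Ru}\le2\int|\bar\partial\theta|^2\|V\|_z^2\,\varrho^{-2Q}e^{-Ru}.$$

Fix $Q$ so that the first factor is positive. The support of $\bar\partial\theta$ is a compact subset of $\Omega$, so $u\ge2m$ there for some $m>0$. Multiply by $e^{Rm}$ and let $R\to\infty$. This gives $V=0$ wherever $\theta=1$ and $0<u<m$.

**Step 6: conclusion.**

Near $E_0$ we now have $S(w(z),t(z))=S(z,0)$. Since $\tau_1,\tau_2$ are independent, $w$ and $t$ are holomorphic. Differentiating the $k$-th component, for $k\le M-1$, gives
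$$w'\,\partial_wS_k+t'\,\partial_tS_k=F^{(k+1)}(z)=S_{k+1}(w,t)=e^t\,\partial_wS_k .$$
By the choice of $M$, this forces $t'=0$ and $w'=e^t$.

So near a point $z=iy$, with $y>0$ small, $t$ is constant and $w$ is a complex affine map $A$. We have $A(0)=w(iy)-iye^t=g(0)+O(y)$, which is nonzero for small $y$.

The identity $e^{(1-s)t}F\circ A=F$ extends to $\mathbb C\setminus(E\cup A^{-1}E)$. Indeed this set is connected, because its complement is closed and has length zero. By (6.1), $E$ is exactly the set of points near which $F$ is unbounded. Hence $A^{-1}E=E$, and in particular $A$ is real. ∎

## Appendix A. Proof of Theorem 1.3

Let $K_0$ be the attractor of $x\mapsto\lambda x$ and $x\mapsto\lambda x+1-\lambda$, where $\lambda\le1/100$. Let $\mathcal C$ be the compact convex set of $1$-Lipschitz functions $h:K_0\to\mathbb R$ with $h(0)=0$. For $h\in\mathcal C$, let $K$ be its graph and $\omega$ the harmonic measure of $K$. The Green function $G=U^\omega-\log\operatorname{cap}K$ vanishes continuously on $K$, by Wiener's criterion.

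**Claim.** *There is an absolute constant $c_*>0$ with $c_*^{|w|}\le\omega(K_w)\le(1-c_*)^{|w|}$.*

$\lhd$ Let $|w|=n$. For $i=0,1$, let $z_i\in K_{wi}$ be the point reached by always passing to a child of smaller mass. By Jensen's formula, the mean of $G$ on the circle $|z-z_i|=\lambda^n/2$ is
$$\int_0^{\lambda^n/2}\omega(B(z_i,t))\,\frac{dt}t .$$
This lies between $\omega(K_{wi})\log\frac1{4\lambda}$ and $2\omega(K_{wi})\log\frac1\lambda$. Both circles are covered by one Harnack chain whose length is an absolute constant. So $\omega(K_{w0})\sim\omega(K_{w1})$ with absolute constants. $\rhd$

Fix $\lambda<c_*$. The same mean value estimate and Harnack's inequality give $G(z)\ge c\,c_*^n$ when $\operatorname{dist}(z,K)\sim\lambda^n$. Hence
$$G(z)/\operatorname{dist}(z,K)\to\infty\quad\text{as }z\to K.\tag{A.1}$$

By the Claim, (P2) applies uniformly in $h$. Together with (P1), it shows that $\omega$ and $\operatorname{cap}K$ depend continuously on $h$. Define
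$$\Phi_h(z)=\int\big(e^{\operatorname{Re}\zeta}-e^{\operatorname{Re}z}\big)\log\frac{|z-\zeta|}{\operatorname{cap}K}\,d\omega(\zeta).$$
On $|z|\le3$ we have $|\nabla\Phi_h|\le C(1+G)\le B$, with $B$ independent of $h$. So the map sending $h$ to
$$x\mapsto B^{-1}\big(\Phi_h(x+ih(x))-\Phi_h(0)\big)$$
is a continuous map of $\mathcal C$ into itself. By Schauder's theorem it has a fixed point $h$.

For this $h$ put
$$v(z)=\int e^{\operatorname{Re}\zeta}\log\frac{|z-\zeta|}{\operatorname{cap}K}\,d\omega(\zeta)-\Phi_h(0)-B\operatorname{Im}z .$$
Then $v$ is harmonic off $K$. The function
$$v-|e^z|G=\Phi_h-\Phi_h(0)-B\operatorname{Im}z$$
is Lipschitz near $K$, and it vanishes on $K$ by the choice of $h$. By (A.1), $v/G-|e^z|\to0$ as $z\to K$. In particular $v$ vanishes on $K$ and is positive at all nearby points off $K$. ∎
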